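\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\D}{\mathcal D}
\newcommand{\K}{\mathcal K}
\newcommand{\pp}{\mathfrak p}
\newcommand{\ir}{\mathrm i}
\newcommand{\er}{\mathrm e}
\newcommand{\dr}{\mathrm d}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

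\begin{document}
\title{Steklov eigenvalues, rough boundaries and random matrices:\\
Classification of local statistics for planar domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine all possible local statistics of the Steklov eigenvalues of bounded Lipschitz planar domains. A point process occurs if and only if it is stationary and has intensity at most one. Each such process is realised by a simply connected domain of class $C^{1,\alpha}$ for every $\alpha<1/2$. In particular, there are fixed planar domains whose Steklov spacings obey the GOE, GUE or Poisson law. The exponent $1/2$ is sharp: above it, every simply connected domain has the statistics of the disk. We also identify the statistics of domains with Brownian boundaries, and show that a scale-invariant singularity of the noise at one point produces the $\mathrm{Sine}_\beta$ process. The proofs reduce the Dirichlet-to-Neumann map at high frequency to a Dirac operator with a white noise potential.
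\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Preliminaries}
Let $\Omega\subset\R^2$ be a bounded Lipschitz domain. Its Steklov eigenvalues $0=\lambda_1<\lambda_2\le\dots$ are the values of $\lambda$ for which the problem
\[
\Delta u=0\quad\text{in }\Omega,\qquad \partial_n u=\lambda u\quad\text{on }\partial\Omega
\]
has a non-zero solution. They form the spectrum of the Dirichlet-to-Neumann map. Weyl's law holds in this generality \cite{KLP}:
\begin{equation}\label{eq:weyl}
x_m:=\frac{|\partial\Omega|}{\pi}\lambda_m=m+o(m).
\end{equation}
The \emph{unfolded eigenvalues} $x_m$ thus have mean spacing one.

On the scale of this spacing, the spectrum is sensitive to the regularity of the boundary. For smooth simply connected domains, $x_{2m}$ and $x_{2m+1}$ are both equal to $2m+O(m^{-\infty})$, see \cite{Roz,Ed}. Levitin, Parnovski, Polterovich and Sher \cite{LPPS} discovered that corners replace this progression by the spectrum of a Dirac operator on a cyclic quantum graph. They treated curvilinear polygons with angles below $\pi$. Galkowski, Malagutti and Wang \cite{GMW} have since covered all Lipschitz curvilinear polygons and improved the remainder.

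Quantum graphs are a standard model for the study of eigenvalue statistics \cite{KoSm}, so it is natural to ask which statistics the Steklov problem can have. In all the cases just listed, $x_m-m$ is bounded. The gaps are then bounded as well, which excludes both Poisson and random matrix statistics. We show that this rigidity comes from the regularity of the boundary, and that for rougher boundaries Weyl's law is the only constraint.

\subsection{Local statistics}
Let $\mathcal M$ be the space of locally finite configurations of points on $\R$, counted with multiplicity. We view them as measures and use the vague topology. A \emph{point process} is a probability measure on $\mathcal M$. It is \emph{stationary} if it is translation invariant, and its \emph{intensity} is then the mean number of points per unit length.

\begin{definition}
A domain $\Omega$ \emph{has local statistics} $\Pi$ if the law of the configuration $\{x_m-x\}_{m\ge1}$, with $x$ uniformly distributed on $[0,T]$, converges weakly to $\Pi$ as $T\to\infty$.
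\end{definition}

Here the domain is fixed, the average is taken only over the spectral parameter, and no passage to a subsequence is allowed.

\subsection{Main results}

\begin{theorem}\label{thm:main}
For a point process $\Pi$, the following are equivalent.
\begin{itemize}
\item[(a)] $\Pi$ is stationary and has intensity at most one.
\item[(b)] Some bounded Lipschitz planar domain has local statistics $\Pi$.
\item[(c)] Some simply connected planar domain, of class $C^{1,\alpha}$ for all $\alpha<1/2$, has local statistics $\Pi$.
\end{itemize}
For any fixed $\alpha<1/2$, the domain in {\rm(c)} can be taken arbitrarily $C^{1,\alpha}$-close to a disk.
\end{theorem}

\begin{corollary}\label{cor:gaps}
Let $\Pi$ be a stationary process of intensity one with no multiple points. Then there is a domain as in Theorem \ref{thm:main}{\rm(c)} for which the measures $\frac1n\sum_{m\le n}\delta_{x_{m+1}-x_m}$ converge weakly to the spacing distribution of $\Pi$.
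\end{corollary}

The exponent $1/2$ cannot be increased.

\begin{theorem}\label{thm:rigid}
A bounded simply connected domain of class $C^{1,\alpha}$ with $\alpha>1/2$ has the same local statistics as the disk, namely the uniformly shifted lattice $2\Z$ with each point counted twice.
\end{theorem}

At the threshold between these two theorems lie the boundaries of Brownian regularity. Let $\T=\R/2\pi\Z$, and write $f(s)=\sum_k\hat f(k)\er^{\ir ks}$. To a real H\"older function
\begin{equation}\label{eq:g}
g(s)=\sum_{k\ge1}\frac2k\left(c_k\er^{\ir ks}+\overline{c_k}\,\er^{-\ir ks}\right)
\end{equation}
we associate the simply connected domain $\Omega_g$ of perimeter $2\pi$ on whose boundary the harmonic measure is proportional to $\er^{g(s)}\dr s$, where $s$ is the arc length. This domain is embedded if $g$ is small, and may be multi-sheeted otherwise, see subsection \ref{sub:domains}.

Let $\xi=\sum_{k\in\Z}\xi_k\er^{\ir ks}$ be complex white noise, so that the $\xi_k$ are independent standard complex Gaussians. If $c_k$ is a constant multiple of $\xi_k$, then $g$ is a Brownian loop. Let $\mathrm{Sine}_\beta$ denote the bulk limit of the Gaussian $\beta$-ensemble \cite{VV}, normalised to have intensity one.

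\begin{theorem}\label{thm:brown}\
\begin{itemize}
\item[(a)] Let $w\in C^\infty(\T)$ be real, and let $c_k=\widehat{w\xi}(k)$. Let $\Sigma$ be the spectrum of the Dirac operator
\[
\begin{pmatrix}-\ir\frac{\dr}{\dr s}&w\xi\\ w\overline\xi&\ir\frac{\dr}{\dr s}\end{pmatrix}
\]
on $\T$, as defined in subsection \ref{sub:limit}. Almost surely, the local statistics of $\Omega_g$ exist and are given by the law of $2(\Sigma-x)$, with $x$ independent and uniform on $[0,1]$.
\item[(b)] Let $\beta>0$, and let real functions $w_\nu\in C^\infty(\T)$, $\nu\ge1$, satisfy
\[
w_\nu(s)^2=\frac1{\pi\beta(2\pi-s)}\quad\text{on }[0,2\pi-1/\nu],\qquad \int_{2\pi-1/\nu}^{2\pi}w_\nu^2\,\dr s\le\frac1\nu.
\]
Set $c_k=\widehat{w_\nu\xi}(k)$ for $K_\nu\le k<K_{\nu+1}$. If $1=K_1<K_2<\dots$ grow sufficiently fast, then almost surely $\Omega_g$ has local statistics $\mathrm{Sine}_\beta$.
\end{itemize}
Both statements remain true if finitely many initial $c_k$ are replaced by zero. This can be used to make $\Omega_g$ embedded.
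\end{theorem}

\subsection{Examples}

\begin{example}
Taking $\Pi=\mathrm{Sine}_1$ or $\mathrm{Sine}_2$ in Corollary \ref{cor:gaps} gives planar domains whose Steklov spacings follow the GOE or the GUE law exactly. The second case occurs although the Steklov problem is invariant under complex conjugation. The Poisson process gives a domain with spacing density $\er^{-t}$.
\end{example}

\begin{example}
The uniformly shifted lattice $\Z$ gives a domain with $x_{m+1}-x_m\to1$ along a set of density one. The pairing of eigenvalues seen on smooth domains is then completely absent. The empty process gives a domain for which almost all intervals of any given length contain no eigenvalue, although \eqref{eq:weyl} holds.
\end{example}

\subsection{Plan of the paper and further directions}
In Section \ref{sec:dtn} we expand the Dirichlet-to-Neumann map to second order in $g$, with a compact remainder, and prove Theorem \ref{thm:rigid}. Section \ref{sec:dirac} introduces the limiting Dirac operators. Section \ref{sec:reduction} contains the main analytic step: near a large frequency $N$, the Steklov spectrum is close to that of a Dirac operator whose potential is built from the coefficients $c_k$ with $k$ near $2N$. The remaining results are proved in Section \ref{sec:proofs}.

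The construction behind Theorem \ref{thm:main} is suggested by the exceptional angles of \cite{LPPS}. Such corners reflect boundary waves completely, and so split the spectrum into independent progressions. We make nearly perfect mirrors out of short arcs of strong noise. All the mirrors carry the same noise up to prescribed phases, and these phases fix the relative positions of the progressions. The number of mirrors grows with the frequency.

Several other ideas come from earlier work. The Fourier analysis of the planar Dirichlet-to-Neumann map through a conformal factor goes back at least to Edward \cite{Ed}. Random matrix statistics in critically disordered one-dimensional models were found by Killip and Stoiciu \cite{KiSt} and by Kritchevski, Valk\'o and Vir\'ag \cite{KVV}. The profile in Theorem \ref{thm:brown}(b) is taken from those works, and the process in part (a) is a periodic counterpart of the critical process of \cite{KVV}. For the stochastic Dirac operator see also \cite{DL}. We are not aware of earlier results on random matrix statistics for the Steklov problem.

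Our domains are obtained probabilistically, and we give no explicit example. Their statistics are caused by roughness rather than by classical chaos, so they are not instances of the Bohigas--Giannoni--Schmit conjecture \cite{BGS}. We do not determine which processes occur for boundaries of class exactly $C^{1,1/2}$.

\section{The Dirichlet-to-Neumann map in the arc length coordinate}\label{sec:dtn}

From now on the perimeter is $2\pi$, and we work with $\lambda_m=x_m/2$. Intensity one in the Introduction therefore becomes intensity two. We write $D=-\ir\,\dr/\dr s$, $e_n=\er^{\ir ns}/\sqrt{2\pi}$ and $\langle t\rangle=1+|t|$.

\subsection{Domains with prescribed harmonic measure}\label{sub:domains}
Let $g\in C^\alpha(\T)$, $0<\alpha<1$, be real with mean zero. Let $\Theta$ be the diffeomorphism of $\T$ with $\Theta(0)=0$ and $\Theta'$ proportional to $\er^g$. Let $F$ be holomorphic in the unit disk, with
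\[
\Re F(\er^{\ir\Theta(s)})=-\log\Theta'(s),\qquad \Im F(0)=0.
\]
Define $\Omega_g$ as the image of the disk under a primitive $\Phi$ of $\er^F$. Then $s\mapsto\Phi(\er^{\ir\Theta(s)})$ has unit speed.

By Privalov's theorem, $F$ is of class $C^\alpha$ up to the boundary, and its norm is small if that of $g$ is small. In that case $\Re\Phi'>0$, so $\Phi$ is injective and $\Omega_g$ is $C^{1,\alpha}$-close to the disk. Conversely, by the Kellogg--Warschawski theorem, every simply connected $C^{1,\alpha}$ domain of perimeter $2\pi$ is congruent to some $\Omega_g$. See \cite{Pom} for these facts.

By conformal invariance, the Dirichlet-to-Neumann map $\D_g$ of $\Omega_g$ is the operator on $L^2(\T)$ with the quadratic form $\langle|D|(u\circ\Theta^{-1}),u\circ\Theta^{-1}\rangle$, $u\in H^{1/2}(\T)$. Since $|D|^{-1}$ has kernel $-\frac1\pi\log|2\sin\frac{s-t}2|$ on functions of mean zero, for smooth $u,v$ we have
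\begin{equation}\label{eq:K}
\langle(\D_g-|D|)u,v\rangle=\iint\K(s,t)\,u'(t)\overline{v'(s)}\,\dr s\,\dr t,\qquad
\K=-\frac1\pi\log\frac{\sin\frac12(\Theta(s)-\Theta(t))}{\sin\frac12(s-t)}.
\end{equation}

\subsection{Expansion to second order}
Let $G$ be a primitive of $g$, and let $G_2$ be a primitive of $g^2$ minus its mean. Put $h=s-t$. The terms of first and second order in $g$ in the kernel $\K$ are
\begin{align*}
\K_1&=-\tfrac1{2\pi}\,(G(s)-G(t))\cot\tfrac h2,\\
\K_2&=-\tfrac1{4\pi}\,(G_2(s)-G_2(t))\cot\tfrac h2+\tfrac1{8\pi}\,(G(s)-G(t))^2\sin^{-2}\tfrac h2.
\end{align*}
Let $V_1$, $V_2$ be the forms obtained by putting $\K_1$, $\K_2$ in place of $\K$ in \eqref{eq:K}.

\begin{lemma}\label{lem:expand}
The form $V_j$ is bounded on $H^r(\T)$ for $r>\max\{0,(1-j\alpha)/2\}$. If $\alpha>1/2$, then $\D_g-|D|-V_1$ is compact on $L^2(\T)$. If $\alpha>1/3$, then $\D_g-|D|-V_1-V_2$ is compact on $L^2(\T)$.
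\end{lemma}

\begin{proof}
Call a kernel regular if it is $C^1$ and has a bounded mixed derivative. All our kernels are regular away from the diagonal. Near the diagonal, let $\av$ denote the average over the arc between $t$ and $s$. Modulo regular kernels, $-\pi\K$, $-\pi\K_1$ and $-\pi\K_2$ are equal to
\[
\log\av\er^g,\qquad \av g,\qquad \tfrac12\left(\av g^2-(\av g)^2\right).
\]
The last two expressions are the first two Taylor terms, with respect to $g$, of the first. Further,
\[
\partial_s\log\av\er^g=\frac1h\left(\frac{\er^{g(s)}}{\av\er^g}-1\right),\qquad
\partial_s\partial_t\log\av\er^g=\frac1{h^2}\left(\frac{\er^{g(s)+g(t)}}{(\av\er^g)^2}-1\right).
\]
The brackets do not change when a constant is added to $g$, and the oscillation of $g$ on the arc is $O(|h|^\alpha)$. We expand the brackets in $g$. If $\mathcal R$ is either $\K_j$ or $\K-\sum_{i<j}\K_i$, this shows that, modulo a regular kernel,
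\[
|\partial_s\mathcal R|+|\partial_t\mathcal R|\le C|h|^{j\alpha-1},\qquad |\partial_s\partial_t\mathcal R|\le C|h|^{j\alpha-2}.
\]
As $\mathcal R$ is symmetric, integration by parts gives
\[
\iint\mathcal R\,u'(t)\overline{v'(s)}=-\frac12\iint\partial_s\partial_t\mathcal R\;(u(s)-u(t))\,\overline{(v(s)-v(t))}.
\]
The first claim follows from the double integral formula for the $H^r$ norm. If $j\alpha>1$, then $\mathcal R$ is $C^1$, and its distributional mixed derivative is the weakly singular kernel estimated above. The form is then $\iint\partial_s\partial_t\mathcal R\;u(t)\overline{v(s)}$, which defines a compact operator.
\end{proof}

The forms $V_1$, $V_2$ are real and annihilate constants. Write $g$ as in \eqref{eq:g}, put $c_{-k}=\overline{c_k}$ and $c_0=0$, and let
\[
\gamma(n,m)=\frac{4nm}{(n+m)^2}=1-\frac{(n-m)^2}{(n+m)^2}.
\]

\begin{lemma}\label{lem:fourier}
For $m,n,n'\ge1$,
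\begin{gather}
\langle V_1e_{n'},e_n\rangle=0,\qquad \langle V_1e_{-m},e_n\rangle=\gamma(n,m)\,c_{n+m},\label{eq:V1}\\
\langle V_2e_{n'},e_n\rangle=\sum_{m\ge1}\frac{\gamma(n,m)\gamma(n',m)}{2m}\,c_{n+m}\overline{c_{n'+m}}.\label{eq:V2d}
\end{gather}
If $1/2\le m/n\le2$, then, with coefficients $b_{kl}$ independent of $g$,
\begin{equation}\label{eq:V2o}
\langle V_2e_{-m},e_n\rangle=\sum_{k+l=m+n}b_{kl}c_kc_l,\qquad |b_{kl}|\le\frac{Cn}{\max\{|k|,|l|\}^2}.
\end{equation}
\end{lemma}

\begin{proof}
Put $z=\er^{\ir s}$ and $\zeta=\er^{\ir t}$. For $k>0$,
\[
(z^k-\zeta^k)\cot\tfrac h2=\ir\Big(z^k+\zeta^k+2\sum_{0<a<k}z^a\zeta^{k-a}\Big).
\]
Hence the entries of $V_1$ between modes of the same sign vanish, and $\langle V_1e_{-m},e_n\rangle=\frac{2mn}{m+n}\hat g(m+n)$. This is \eqref{eq:V1}.

The first term of $\K_2$ is $\K_1$ with $g$ replaced by $g^2/2$, up to its mean. The second term is the kernel of $-\frac12[[|D|,G],G]$, and
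\[
\langle[[|D|,G],G]e_a,e_b\rangle=-\sum_{k+l=b-a}\frac{\hat g(k)\hat g(l)}{kl}\left(|a|+|b|-|a+k|-|a+l|\right).
\]
For $a=n'$, $b=n$, the bracket vanishes unless $a+k$ or $a+l$ is a negative integer $-m$, in which case it equals $-2m$. This gives \eqref{eq:V2d}.

For $a=-m$, $b=n$ and $p=m+n$ we obtain
\[
\langle V_2e_{-m},e_n\rangle=mn\sum_{k+l=p}\hat g(k)\hat g(l)\left(\frac1p-\frac{p-|k-m|-|k-n|}{2kl}\right).
\]
The bracket equals $-k/(pl)$ for $k\le\min\{m,n\}$, equals $-l/(pk)$ for $k\ge\max\{m,n\}$, and is $O(1/n)$ in between. Since $\hat g(k)=2c_k/|k|$, this proves \eqref{eq:V2o}.
\end{proof}

\subsection{Comparison of spectra}
Call $\mu,\mu'\in\mathcal M$ \emph{$\varepsilon$-close} if for every $[a,b]\subset[-1/\varepsilon,1/\varepsilon]$,
\[
\mu([a,b])\le\mu'([a-\varepsilon,b+\varepsilon]),\qquad \mu'([a,b])\le\mu([a-\varepsilon,b+\varepsilon]).
\]
Suppose that $\mu_n$ and $\mu_n'$ are $\varepsilon_n$-close, with $\varepsilon_n\to0$. Then convergence of one sequence implies convergence of the other to the same limit. By Skorokhod's representation, the same holds for convergence in law of random configurations which are $\varepsilon_n$-close with probability tending to one.

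\begin{lemma}\label{lem:close}
Let $H$, $H'$ be self-adjoint operators with compact resolvents, acting on closed subspaces of one Hilbert space. Extend the resolvents by zero.
\begin{itemize}
\item[(a)] For each $\varepsilon>0$ there is $\eta(\varepsilon)>0$, independent of the operators, such that their spectra are $\varepsilon$-close whenever $\|(H-\ir)^{-1}-(H'-\ir)^{-1}\|\le\eta(\varepsilon)$.
\item[(b)] If the subspaces coincide and $H-H'$ is compact, then $\Spec H-x$ and $\Spec H'-x$ are $o(1)$-close as $x\to\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
Consider the trapezoidal functions $f$ equal to one on $[a,b]$ and to zero outside $[a-\varepsilon,b+\varepsilon]$, where $[a,b]\subset[-1/\varepsilon,1/\varepsilon]$. They form a compact subset of $C_0(\R)$. Approximating them by polynomials in $(t\pm\ir)^{-1}$ without constant term, we get $\|f(H)-f(H')\|<1$ if $\eta$ is small. Then $f(H')$ is injective on the spectral subspace of $H$ for $[a,b]$, and vice versa. This proves (a).

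For (b), note that $(H'-x\mp\ir)^{-1}\to0$ strongly. Hence $(H-H')(H'-x-\ir)^{-1}\to0$ in norm, and (a) applies by the resolvent identity.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rigid}}
We may assume that $1/2<\alpha<1$ and $\Omega=\Omega_g$. By Lemmas \ref{lem:expand} and \ref{lem:close}(b), it is enough to consider $|D|+V_1$. For $N\in\mathbb N$ put $B=\langle|D|-N\rangle$. By \eqref{eq:V1}, the Hilbert--Schmidt norm $h_N$ of $B^{-1/2}V_1B^{-1/2}$ satisfies
\[
h_N^2\le2\sum_k|c_k|^2\sum_{\substack{n+m=k\\ n,m\ge1}}\frac1{\langle n-N\rangle\langle m-N\rangle}\le C\sum_k|c_k|^2\,\frac{\log(N+k)}{\langle k-2N\rangle}.
\]
Since $g\in C^\alpha$, we have $\sum_{2^j\le k<2^{j+1}}|c_k|^2\le C2^{j(2-2\alpha)}$. Therefore
\[
\frac1T\sum_{T\le N\le2T}h_N^2\le C\sum_k|c_k|^2\,\frac{\log^2(T+k)}{T+k}\le CT^{1-2\alpha}\log^2T\to0.
\]
So $h_N\to0$ along a set of density one. As $\|B^{1/2}(|D|-N-\ir)^{-1}B^{1/2}\|\le\sqrt2$, the Neumann series shows that the resolvents of $|D|+V_1$ and $|D|$ at $N+\ir$ differ by $O(h_N)$ along this set. Lemma \ref{lem:close}(a) completes the proof.\qed

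\section{Auxiliary problems. Dirac operators with white noise}\label{sec:dirac}

\subsection{Patterns and transfer matrices}

\begin{definition}
A \emph{pattern} is a triple $\pp=(J,w,\phi)$, where $J\in\mathbb N$, $\phi=(\phi_0,\dots,\phi_{J-1})\in\R^J$, and $w\in C^\infty(\T)$ is real. Put $d=2\pi/J$. If $J>1$, we require $w$ to be supported in $(0,d)$. The arcs $[rd,(r+1)d]$ are called \emph{cells}. For a distribution $f$ on $\T$ we set
\[
(\pp f)(s)=\sum_{r=0}^{J-1}\er^{\ir\phi_r}(wf)(s-rd).
\]
We also write $I(s)=\sum_rw(s-rd)^2$ and $|\pp|=J+\|w\|_{C^{20}}$.
\end{definition}

Thus $\pp$ copies $wf$ into every cell, with prescribed phases. In terms of Fourier coefficients,
\begin{equation}\label{eq:pattern}
\widehat{\pp f}(k)=p(k)\sum_l\hat w(k-l)\hat f(l),\qquad p(k)=\sum_r\er^{\ir\phi_r-\ir krd}.
\end{equation}
The sequence $p$ is $J$-periodic.

For smooth $q$ and smooth real $v$, consider the self-adjoint operator on $L^2(\T;\mathbb C^2)$
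\[
H(q,v)=\mathtt SD+v+\mathtt Q,\qquad \mathtt S=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad \mathtt Q=\begin{pmatrix}0&q\\ \overline q&0\end{pmatrix}.
\]
Its transfer matrix $\mathtt T(s,\sigma)$ is defined by
\begin{equation}\label{eq:transfer}
\partial_s\mathtt T=\ir\mathtt S(\sigma-v-\mathtt Q)\mathtt T,\qquad \mathtt T(0,\sigma)=\mathrm{Id}.
\end{equation}
It has determinant one, and belongs to $SU(1,1)$ for real $\sigma$. The eigenvalues of $H(q,v)$, with multiplicity, are the zeros of the entire function $2-\Tr\mathtt T(2\pi,\sigma)$. We write $\mathtt B(\theta)=\er^{\ir\theta\mathtt S}$.

\subsection{The white noise limit}\label{sub:limit}
Let $Z(s)=\int_0^s\xi$. This is a complex Brownian motion with $\E|Z(s)|^2=2\pi s$. For $q=\pp\xi$ we interpret \eqref{eq:transfer} on each cell as a Stratonovich equation driven by $Z|_{[0,d]}$. We denote its solution by $\mathtt T_\infty$.

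Let $\xi^{(L)}=\sum_{|k|\le L}\xi_k\er^{\ir ks}$, and let $\mathtt T_L$ be the transfer matrix of $H(\pp\xi^{(L)},v)$. We use two results from rough path theory \cite[Chapters 10 and 15]{FV}. Fix $1/3<\alpha<1/2$.
\begin{itemize}
\item The partial sums of an orthonormal (Karhunen--Lo\`eve) expansion of Brownian motion, with their iterated integrals, converge in probability to the Stratonovich lift in the $\alpha$-H\"older rough path metric.
\item Integration of smooth one-forms, and the solution map of a linear equation, are continuous in this metric.
\end{itemize}
The real and imaginary parts of $\int_0^s\xi^{(L)}$ are partial sums of this kind. It follows that
\begin{equation}\label{eq:WZ}
\mathtt T_L(\cdot,\sigma)\to\mathtt T_\infty(\cdot,\sigma)\quad\text{in }C^\alpha[0,2\pi],\text{ in probability}.
\end{equation}
The convergence is uniform for $\sigma$ in a compact subset of $\mathbb C$ and $v$ in a bounded subset $\mathcal V$ of a finite-dimensional space of smooth functions. The limit is continuous in $v$.

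Solutions of $f'=\ir\mathtt S(\sigma-v-\mathtt Q)f$ satisfy $\langle\mathtt Sf,f\rangle'=-2\Im\sigma\,|f|^2$, and this identity survives in the limit. Hence $2-\Tr\mathtt T_\infty(2\pi,\sigma)$ has only real zeros. Let $\Sigma(\pp,v)\in\mathcal M$ be its zero set. By Hurwitz's theorem,
\begin{equation}\label{eq:specconv}
\Spec H(\pp\xi^{(L)},v)\to\Sigma(\pp,v)\quad\text{in law as }L\to\infty,\text{ uniformly in }v\in\mathcal V.
\end{equation}
Let $\Pi(\pp,v)$ be the law of $\Sigma(\pp,v)-x$, where $x$ is independent and uniform on $[0,J]$. The set $\Sigma$ in Theorem \ref{thm:brown}(a) is $\Sigma((1,w,0),0)$.

\begin{lemma}\label{lem:gauge}
The process $\Pi(\pp,v)$ is stationary. It does not change if a smooth real $d$-periodic function is added to $v$.
\end{lemma}

\begin{proof}
The substitution $f=\mathtt B(\chi(s))\tilde f$ replaces $(q,v)$ by $(\er^{-2\ir\chi}q,v+\chi')$. If $\er^{\ir\chi}$ is $d$-periodic, it preserves the periodic boundary condition. In that case $\er^{-2\ir\chi}\pp\xi=\pp(\er^{-2\ir\chi}\xi)$, which has the same law as $\pp\xi$.

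The choice $\chi=Js$ shows that the law of $\Sigma(\pp,v)$ is invariant under translation by $J$. This gives stationarity. Choosing $\chi$ to be $d$-periodic, we can replace any $d$-periodic part of $v$ by its mean, which only translates the spectrum.
\end{proof}

For real $\sigma$, consider a solution of the form $f=(\varrho\er^{\ir\theta},\varrho\er^{-\ir\theta})$. On the first cell, with $\phi_0=0$, It\^o's formula gives
\begin{equation}\label{eq:prufer}
\dr\theta=(\sigma-v)\,\dr s-w\Re(\er^{-2\ir\theta}\dr Z),\qquad
\dr\log\varrho=\pi w^2\,\dr s+w\Im(\er^{-2\ir\theta}\dr Z).
\end{equation}
The increment of $\log\varrho$ across the cell is therefore Gaussian, with mean and variance both equal to $\pi\int w^2$. In particular,
\begin{equation}\label{eq:growth}
\text{the norm of the transfer matrix across a cell tends to $\infty$ in probability as }\textstyle\int w^2\to\infty.
\end{equation}

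\subsection{A resolvent estimate}
Fix $\kappa=9/20$, and put
\[
\Gamma(H)=\|\langle D\rangle^\kappa(H-\ir)^{-1}\langle D\rangle^\kappa\|.
\]

\begin{lemma}\label{lem:weighted}
Let $\kappa<\alpha<1/2$. Then $\Gamma(H(q,v))\le C\|\mathtt T(\cdot,0)\|^4_{C^\alpha[0,2\pi]}$, where $C$ depends only on $\alpha$. Consequently, the random variables $\Gamma(H(\pp\xi^{(L)},v))$, $L\ge1$, $v\in\mathcal V$, are bounded in probability.
\end{lemma}

\begin{proof}
Put $\mathtt T=\mathtt T(\cdot,0)$ and $\Lambda=\|\mathtt T\|_{C^\alpha}$. Since $\kappa<1/2$, the spaces $H^{\pm\kappa}$ on $\T$ and on $(0,2\pi)$ coincide. Since $\alpha>\kappa$, multiplication by $\mathtt T^{\pm1}$ has norm at most $C\Lambda$ on them.

If $(H\mp\ir)f=h$, then $(\mathtt T^{-1}f)'=\ir\mathtt T^{-1}\mathtt S(h\pm\ir f)$ on $(0,2\pi)$. As $1-\kappa>\kappa$, this implies
\[
\|f\|_{H^\kappa}\le C\Lambda^2\left(\|f\|_{L^2}+\|h\|_{H^{-\kappa}}\right).
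\]
Since $\|f\|_{L^2}\le\|h\|_{L^2}$, we get $\|f\|_{H^\kappa}\le C\Lambda^2\|h\|_{L^2}$. By duality, $\|f\|_{L^2}\le C\Lambda^2\|h\|_{H^{-\kappa}}$. Substituting this into the display proves the estimate. The last statement follows from \eqref{eq:WZ}.
\end{proof}

\section{Reduction to a Dirac operator}\label{sec:reduction}

\subsection{Statement}
Let $\pp_\nu=(J_\nu,w_\nu,\phi^\nu)$, $\nu\ge1$, be patterns, and let $I_\nu$, $p_\nu$ be the corresponding functions $I$, $p$. Put $I_0=0$ and
\[
\mathcal V_\nu=\left\{a_{\nu-1}I_{\nu-1}+a_\nu I_\nu+a_{\nu+1}I_{\nu+1}:\ |a_{\nu-1}|,|a_\nu|,|a_{\nu+1}|\le\nu^2\right\}.
\]
Given integers $1=K_1<K_2<\dots$ and $k_0\ge1$, we call $[K_\nu,K_{\nu+1})$ the $\nu$-th \emph{block}, and set
\begin{equation}\label{eq:ck}
c_k=\widehat{\pp_\nu\xi}(k)\quad\text{if }k\ge k_0\text{ is in the $\nu$-th block},\qquad c_k=0\quad\text{if }1\le k<k_0.
\end{equation}

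\begin{theorem}\label{thm:transfer}
Suppose that $\Pi(\pp_\nu,v_\nu)\to\Pi$ for every choice of $v_\nu\in\mathcal V_\nu$. If the $K_\nu$ grow sufficiently fast, then for every $k_0$ the following holds almost surely. The function $g$ given by \eqref{eq:g} and \eqref{eq:ck} belongs to $C^\alpha$ for all $\alpha<1/2$, and the law of $\Spec\D_g-x$, with $x$ uniform on $[0,T]$, converges to $\Pi$.
\end{theorem}

Until subsection \ref{sub:lln} we only assume that
\begin{equation}\label{eq:Knu}
K_{\nu+1}\ge K_\nu^2,\qquad \log K_\nu\ge\nu+|\pp_\nu|+|\pp_{\nu+1}|,\qquad \nu\ge2.
\end{equation}
An integer $N$ is \emph{admissible of generation $\nu$} if it is a multiple of $J_\nu$ and
\[
(1+1/\nu)K_\nu\le2N\le(1-1/\nu)K_{\nu+1}.
\]
The corresponding intervals $[N,N+J_\nu)$ cover a subset of $\R_+$ of density one. The distance from $2N$ to every $K_\mu$ is at least $N/\nu$.

For such $N$ put $M=\lfloor N^{4/5}\rfloor$, $L=\lfloor N^{9/10}\rfloor$, and
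\[
\omega_m=\frac1{2m}-\frac{\mathbf 1_{\{|m-N|>M\}}}{m-N},\qquad
a_\mu(N)=\sum_{\substack{m\ge1\\ K_\mu\le N+m<K_{\mu+1}}}\omega_m\gamma(N,m)^2.
\]
The terms with $|m-N|\le N/(2\nu)$ all belong to $a_\nu(N)$. Their sum is $O(1)$, because $1/(m-N)$ is odd in $m-N$ and $\gamma^2=1+O((m-N)^2/N^2)$. The absolute values of all other terms add up to $O(\nu)$. Hence, for large $\nu$,
\[
v_N:=\sum_{|\mu-\nu|\le1}a_\mu(N)I_\mu\in\mathcal V_\nu.
\]
Finally, let
\[
q_N=\pp_\nu\Big(\sum_{|k|\le L}\xi_{2N+k}\er^{\ir ks}\Big),\qquad H_N=H(q_N,v_N).
\]
The operator $H_N$ has the same law as $H(\pp_\nu\xi^{(L)},v_N)$, and depends only on the $\xi_k$ with $|k-2N|\le L$.

We embed $L^2(\T)$ isometrically into $L^2(\T;\mathbb C^2)$ by
\[
e_{N+j}\mapsto(e_j,0)\quad(j\ge-N),\qquad e_{-N-j}\mapsto(0,e_{-j})\quad(j>-N).
\]
Then $|D|-N$ becomes a restriction of $\mathtt SD$. We denote both operators by $A$. Let $\D'=|D|+V_1+V_2$, defined as a form sum.

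\begin{proposition}\label{prop:reduction}
Almost surely, for all sufficiently large admissible $N$ with $\Gamma(H_N)\le\log N$,
\[
\left\|(\D'-N-\ir)^{-1}-(H_N-\ir)^{-1}\right\|\le N^{-1/100}.
\]
\end{proposition}

We write $X\prec Y$, or $X=O_\prec(Y)$, if for each $\varepsilon>0$ we almost surely have $|X|\le N^\varepsilon Y$ for all large admissible $N$, uniformly in all other indices. By \eqref{eq:Knu}, the quantities $\nu$, $|\pp_{\nu-1}|$, $|\pp_\nu|$, $|\pp_{\nu+1}|$ and $\|v_N\|_\infty$ are all $O_\prec(1)$.

\subsection{Gaussian estimates}
By \eqref{eq:pattern} and \eqref{eq:Knu}, for $k\ge1$,
\[
c_k=\sum_l\rho_{kl}\xi_l,\qquad |\rho_{kl}|\le C\log^2(k+1)\langle k-l\rangle^{-20}.
\]
Therefore, for $k,l\ge1$,
\begin{equation}\label{eq:cov}
\E c_kc_l=0,\qquad |\E c_k\overline{c_l}|\le C\log^4(k+l)\langle k-l\rangle^{-20}.
\end{equation}
If $k,l\ge k_0$ both lie in the $\mu$-th block, then
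\begin{equation}\label{eq:cov2}
\E c_k\overline{c_l}=p_\mu(k)\overline{p_\mu(l)}\,\widehat{w_\mu^2}(k-l).
\end{equation}

By Schur's test, the matrix $\rho_{kl}/\log^2(k+1)$ is bounded on $\ell^2$. Consequently, at any given point, the part of $g$ with frequencies in $[2^j,2^{j+1})$ has variance $O(j^42^{-j})$. Bernstein's inequality, a union bound and the Borel--Cantelli lemma show that its supremum is almost surely $O(j^32^{-j/2})$. Thus $g\in C^\alpha$ for all $\alpha<1/2$. The same argument gives $\|q_N\|_\infty\prec L^{1/2}$.

For $|k|\le2M$, the integer $2N+k$ lies in the $\nu$-th block, and $p_\nu(2N+k)=p_\nu(k)$. The decay of $\hat w_\nu$ then gives
\begin{equation}\label{eq:qc}
c_{2N+k}\prec1,\qquad \hat q_N(k)-c_{2N+k}\prec N^{-2}.
\end{equation}

Now let $X=\sum_{k,l\ne0}b_{kl}c_kc_l$ have deterministic coefficients. By Wick's formula and the boundedness noted above, the variance of $X$ is at most a constant times $\sum|b_{kl}|^2\log^8(|k|+|l|)$. All moments of a Gaussian polynomial of degree two are controlled by its second moment \cite{Jan}. Hence, for any family of polynomially many such forms for each $N$,
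\begin{equation}\label{eq:chaos}
X-\E X\prec\Big(\sum|b_{kl}|^2\log^8(|k|+|l|)\Big)^{1/2}.
\end{equation}
The same bound holds, without the logarithms, for quadratic forms in the coefficients of $q_N$.

\subsection{Elimination of non-resonant frequencies}
Let $P$ be the spectral projection of $A$ onto $[-M,M]$, and put $Q=1-P$ and $Y=Q|A|^{-1/2}$. The ranges of $P$ for our two operators coincide. We write each of the operators $\D'-N$ and $H_N$ as $A+V$, with $V=V'+V''$, where
\[
(V',V'')=(V_1,V_2)\ \text{ for }\D'-N,\qquad (V',V'')=(\mathtt Q,v_N)\ \text{ for }H_N.
\]
In both cases,
\begin{equation}\label{eq:bounds}
\begin{aligned}
\|YV'Y\|&\prec N^{1/2}M^{-1},&\qquad \|PV'Y\|&\prec N^{1/2}M^{-1/2},\\
\|YV''Y\|&\prec M^{-1},& \|PV''Y\|&\prec M^{-1/2}.
\end{aligned}
\end{equation}
For $H_N$ this follows from the bounds on $\|q_N\|_\infty$ and $\|v_N\|_\infty$. For $\D'$, Lemma \ref{lem:expand} shows that $V_1$ is bounded on $H^{1/4+\varepsilon}$ and $V_2$ on $H^\varepsilon$. It remains to note that on $L^2(\T)$, for $0\le r\le1/2$, we have $\|\langle D\rangle^rY\|\le CN^rM^{-1/2}$ and $\|\langle D\rangle^rP\|\le CN^r$.

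By \eqref{eq:bounds}, the inverse of $Q(A+V-\ir)Q$ on the range of $Q$ is
\[
\mathcal G=Y\left(\sgn A+YVY-\ir Y^2\right)^{-1}Y=Y\left(\sgn A+O_\prec(N^{1/2}M^{-1})\right)Y.
\]
Thus the Schur complement $\mathcal S=P(A+V-\ir)P-PV\mathcal GVP$ satisfies
\begin{equation}\label{eq:schur}
\mathcal S=P(A+V-\ir)P-PV'QA^{-1}V'P+O_\prec(N^{3/2}M^{-2}),
\end{equation}
and the error here is $O_\prec(N^{-1/10})$. We also have
\[
(A+V-\ir)^{-1}=\mathcal G+(P-\mathcal GVP)\,\mathcal S^{-1}(P-PV\mathcal G).
\]
In particular $\mathcal S^{-1}=P(A+V-\ir)^{-1}P$ has norm at most one. The norms of $\mathcal G$, $\mathcal GVP$ and $PV\mathcal G$ are $O_\prec(N^{1/2}M^{-1})$, so
\begin{equation}\label{eq:resS}
\left\|(A+V-\ir)^{-1}-\mathcal S^{-1}P\right\|\prec N^{-3/10}.
\end{equation}

\subsection{Proof of Proposition \ref{prop:reduction}}
Let $\mathcal S_\D$ and $\mathcal S_H$ be the two Schur complements, and let $W$ be the difference of their main terms in \eqref{eq:schur}. We claim that in the Fourier basis
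\begin{equation}\label{eq:entries}
\text{every entry of $W$ is }O_\prec(N^{-1/10}).
\end{equation}
Both operators commute with $(f_1,f_2)\mapsto(\overline{f_2},\overline{f_1})$, so it suffices to treat one off-diagonal and one diagonal block. Below $|j|,|j'|\le M$.

\emph{The off-diagonal block.} Since $V'$ interchanges the two components, the second-order term in \eqref{eq:schur} does not contribute. The entries are
\[
\gamma(N+j,N+j')\,c_{2N+j+j'}-\hat q_N(j+j')+\langle V_2e_{-N-j'},e_{N+j}\rangle.
\]
By \eqref{eq:qc}, the first two terms together are $O_\prec(M^2/N^2)$. By \eqref{eq:V2o} and \eqref{eq:cov}, the mean of the third is $O_\prec(N^{-20})$. By \eqref{eq:chaos}, its fluctuation is $O_\prec(N^{-1/2})$.

\emph{The diagonal block.} By \eqref{eq:V1} and \eqref{eq:V2d}, the entries are $X-\hat v_N(j-j')+X'$, where
\begin{align*}
X&=\sum_{m\ge1}\omega_m\,\gamma(N+j,m)\,\gamma(N+j',m)\,c_{N+j+m}\overline{c_{N+j'+m}},\\
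X'&=\sum_{|l|>M}\frac{\hat q_N(j+l)\,\overline{\hat q_N(j'+l)}}{l}.
\end{align*}
By \eqref{eq:chaos}, both sums differ from their means by $O_\prec(M^{-1/2})$.

We compute $\E X$, using \eqref{eq:cov} for the errors.
\begin{itemize}
\item We have $\gamma(N+j,m)=\gamma(N,m)(1+O(M/N))$, and $\sum_m|\omega_m|\gamma(N,m)^2\log^4(N+m)\prec1$. So replacing both factors by $\gamma(N,m)$ costs $O_\prec(M/N)$.
\item The blocks with $\mu\le\nu-2$ do not occur, since $N-M>K_{\nu-1}$. Those with $\mu\ge\nu+2$ have $m\ge N^2$, and contribute $O_\prec(N^{-2})$.
\item If $N+m$ is within $M$ of $K_\nu$, $K_{\nu+1}$ or $K_{\nu+2}$, then $|m-N|\ge N/(2\nu)$. These $O(M)$ terms contribute $O_\prec(M/N)$.
\end{itemize}
In the remaining terms, $N+j+m$ and $N+j'+m$ lie in the same block as $N+m$, say the $\mu$-th. By \eqref{eq:cov2}, the covariance is then a $J_\mu$-periodic function of $m$, with average
\[
\sum_{r=0}^{J_\mu-1}\er^{-2\pi\ir r(j-j')/J_\mu}\,\widehat{w_\mu^2}(j-j')=\hat I_\mu(j-j').
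\]
The sequence $\omega_m\gamma(N,m)^2$ has total variation $O(1/M)$. Summation by parts therefore lets us replace the covariance by its average at a cost $O_\prec(1/M)$. Altogether,
\[
\E X=\sum_{|\mu-\nu|\le1}a_\mu(N)\hat I_\mu(j-j')+O_\prec(M/N)=\hat v_N(j-j')+O_\prec(N^{-1/5}).
\]

Next consider $\E X'$. For $|l|\le L-2M$, the mean of the numerator is a $J_\nu$-periodic function of $l$, up to an error $O_\prec(M^{-10})$. Its average contributes nothing, because $1/l$ is odd. The remaining part contributes $O_\prec(1/M)$, again by summation by parts. The terms with $\big||l|-L\big|\le2M$ contribute $O_\prec(M/L)$. The terms with larger $|l|$ contribute $O_\prec(M^{-10})$, by the decay of $\hat w_\nu$. Since $M/L=O(N^{-1/10})$, this proves \eqref{eq:entries}.

Put $B=\langle A\rangle$. Estimating the Hilbert--Schmidt norm by \eqref{eq:entries}, and using \eqref{eq:schur}, we get
\[
\left\|B^{-\kappa}(\mathcal S_\D-\mathcal S_H)B^{-\kappa}\right\|\prec N^{-1/10}M^{1-2\kappa}\le N^{-1/50}.
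\]
On the other hand, $\|B^\kappa\mathcal S_H^{-1}B^\kappa\|\le\Gamma(H_N)\le\log N$. The Neumann series now gives $\|\mathcal S_\D^{-1}-\mathcal S_H^{-1}\|\prec N^{-1/50}$. Together with \eqref{eq:resS}, this proves the proposition.\qed

\subsection{Proof of Theorem \ref{thm:transfer}}\label{sub:lln}
Fix a metric $\dist$ for the weak convergence of point processes. In addition to \eqref{eq:Knu}, take $K_\nu$ so large that the following hold for all $N\ge K_\nu/2$ and $v\in\mathcal V_\nu$, with $L=\lfloor N^{9/10}\rfloor$.
\begin{itemize}
\item[(i)] The law of $\Spec H(\pp_\nu\xi^{(L)},v)-x$, with $x$ uniform on $[0,J_\nu]$, is within $1/\nu$ of $\Pi(\pp_\nu,v)$.
\item[(ii)] The probability that $\Gamma(H(\pp_\nu\xi^{(L)},v))>\log N$ is at most $1/\nu$.
\item[(iii)] $N^{-1/100}\le\eta\big(1/(\nu+2J_\nu)\big)$, where $\eta$ is given by Lemma \ref{lem:close}.
\end{itemize}
This is possible by \eqref{eq:specconv} and Lemma \ref{lem:weighted}. These conditions involve only the patterns, and not the other $K_\mu$.

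Let $\mathcal F$ be a bounded continuous function on $\mathcal M$. For admissible $N$ of generation $\nu$, put
\[
y_N=\int_0^{J_\nu}\mathcal F(\Spec H_N-x)\,\dr x.
\]
Then $|y_N|\le CJ_\nu$, and $y_N$ depends only on the $\xi_k$ with $|k-2N|\le N^{9/10}$. Hence $T^{-1}\sum_{N\le T}y_N$ has variance $O(T^{-1/10})$. By (i) and the hypothesis of the theorem, its mean tends to $\int\mathcal F\,\dr\Pi$. The Borel--Cantelli lemma gives almost sure convergence along $T=n^{20}$, and the bound on $y_N$ extends it to all $T$. We apply this to a countable convergence-determining family of functions $\mathcal F$.

The same argument applies to $J_\nu$ times the indicator of $\{\Gamma(H_N)>\log N\}$. By (ii), the intervals $[N,N+J_\nu)$ for which this event occurs almost surely have density zero.

Fix an outcome with these properties for which Proposition \ref{prop:reduction} also holds. Let $x$ be uniform on $[0,T]$. With probability tending to one, $x\in[N,N+J_\nu)$ for an admissible $N$ of large generation with $\Gamma(H_N)\le\log N$. We have just shown that the law of $\Spec H_N-(x-N)$ tends to $\Pi$. By Proposition \ref{prop:reduction}, (iii) and Lemma \ref{lem:close}(a), this configuration is $1/\nu$-close to $\Spec\D'-x$. Finally, $\D_g-\D'$ is compact by Lemma \ref{lem:expand}, so Lemma \ref{lem:close}(b) allows us to replace $\D'$ by $\D_g$.\qed

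\section{Proofs of the main results}\label{sec:proofs}

\subsection{Mirrors}
Given $J\ge2$ and $x_0,\dots,x_{J-1}\in\R$, consider the periodic configuration
\begin{equation}\label{eq:X}
X=\sum_{r=0}^{J-1}\sum_{n\in\Z}\delta_{x_r+nJ/2}.
\end{equation}
Let $\Pi_X$ be the law of $X-x$, with $x$ uniform on $[0,J]$. For a real function $u$ on $\T$, let $u_r$ be its mean over the cell $[rd,(r+1)d]$. Let $X^u$ be obtained from $X$ by replacing each $x_r$ with $x_r+u_r$.

\begin{proposition}\label{prop:mirrors}
Let $0<\varepsilon\le1$, and let $\mathcal U$ be a bounded subset of a finite-dimensional space of smooth real functions. There is a pattern $\pp=(J,w,\phi)$, with $w$ supported in $(0,\varepsilon/J)$, such that
\[
\dist(\Pi(\pp,u),\Pi_{X^u})\le\varepsilon\qquad\text{for all }u\in\mathcal U.
\]
\end{proposition}

\begin{proof}
Let $\bar x$ be the mean of the $x_r$. Choose the phases so that $\phi_r-\phi_{r+1}=-2d(x_r-\bar x)$, with indices taken modulo $J$. This is possible because the right-hand sides add up to zero. Fix $w_0\in C_c^\infty(0,1)$ with $\int w_0^2=1$, and let $w(s)=(\tau/\ell)^{1/2}w_0(s/\ell)$.

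First fix $\tau$ and let $\ell\to0$. After Brownian rescaling, the transfer equation on $[rd,rd+\ell]$ has a noise term independent of $\ell$, and a drift of size $O(\ell)$. The noise is the same in every cell, up to the factor $\er^{\ir\phi_r}$. Therefore $\mathtt T_\infty(2\pi,\sigma)$ converges in law to
\begin{equation}\label{eq:product}
\prod_{r=J-1}^{0}\mathtt B\big(d(\sigma-u_r)\big)\,\mathtt B(\phi_r/2)\,\mathtt X\,\mathtt B(-\phi_r/2),
\end{equation}
locally uniformly in $\sigma$ and uniformly in $u$. Here $\mathtt X\in SU(1,1)$ is one random matrix, independent of $r$, $\sigma$ and $u$. Write
\[
\mathtt X=\mathtt B(\psi)\begin{pmatrix}\cosh t&\sinh t\\ \sinh t&\cosh t\end{pmatrix}\mathtt B(\psi'),\qquad t\ge0.
\]
By \eqref{eq:growth}, $t\to\infty$ in probability as $\tau\to\infty$. The middle matrix equals $\er^t\mathbf e\mathbf e^\top+O(\er^{-t})$, where $\mathbf e=(1,1)^\top/\sqrt2$. Moreover, $\mathbf e^\top\mathtt B(\theta)\mathbf e=\cos\theta$. Hence the trace of \eqref{eq:product}, minus two, is
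\[
\er^{Jt}\left(\prod_{r=0}^{J-1}\cos\big(d(\sigma-x_r-u_r+\bar x)+\psi+\psi'\big)+O(\er^{-t})\right),
\]
uniformly for $\sigma$ in compact sets and $u\in\mathcal U$.

Since $\pi/d=J/2$, the zero set of the product of cosines is a translate of $X^u$. The uniform shift in the definition of $\Pi(\pp,u)$ absorbs this translation. The products form a precompact family of entire functions whose closure does not contain zero, so Hurwitz's theorem applies uniformly. It remains to take $\tau$ large and then $\ell$ small.
\end{proof}

\begin{lemma}\label{lem:periodic}
Every stationary process $\Pi$ of intensity at most two is a weak limit of processes $\Pi_X$ with $X$ of the form \eqref{eq:X}.
\end{lemma}

\begin{proof}
It suffices to approximate the integrals of finitely many bounded continuous functions on $\mathcal M$, each depending only on the points in a fixed bounded interval. Restrict $n$ independent samples of $\Pi$ to $[0,R)$, and place them side by side in $[0,nR)$. By the law of large numbers, as $n\to\infty$, the averages of our functions over translations tend to limits within $O(1/R)$ of the required integrals. The number of points is at most $(2+o(1))nR$.

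Append an empty interval of length $o(n)$, so that the total length becomes $J/2$ for an integer $J$ not smaller than the number of points. Add the missing points, all at one location, and repeat the result periodically. These changes affect a proportion $o(1)$ of the translations. Letting $n\to\infty$ and then $R\to\infty$ proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Clearly (c) implies (b). Assume (b). The limit of averages over translations is stationary, and \eqref{eq:weyl} together with Fatou's lemma bounds its intensity by one. This gives (a).

Assume (a), and dilate $\Pi$ by the factor $1/2$, so that its intensity is at most two. By Lemma \ref{lem:periodic}, there are configurations $X_\nu$ with $J_\nu$ points per period such that $\Pi_{X_\nu}\to\Pi$. Passing to multiples of the periods, we may assume that $J_{\nu-1}$ divides $J_\nu$ and that $J_\nu\ge\nu J_{\nu-1}$. Choose the patterns $\pp_\nu$ successively by Proposition \ref{prop:mirrors}, with
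\[
X=X_\nu,\qquad \varepsilon=1/\nu,\qquad \mathcal U=\{aI_{\nu-1}:|a|\le\nu^2\}.
\]

Let $v_\nu\in\mathcal V_\nu$, and let $u$ be its term proportional to $I_{\nu-1}$. The functions $I_\nu$ and $I_{\nu+1}$ are $2\pi/J_\nu$-periodic. By Lemma \ref{lem:gauge}, $\Pi(\pp_\nu,v_\nu)=\Pi(\pp_\nu,u)$, and this process is within $1/\nu$ of $\Pi_{X_\nu^u}$.

The function $u$ is supported in $J_{\nu-1}$ arcs of total length at most $1/(\nu-1)$. These arcs meet only a proportion $O(1/\nu)$ of the $J_\nu$ cells. So $X_\nu^u$ is obtained from $X_\nu$ by moving a proportion $O(1/\nu)$ of the points. After a common uniform shift, the two configurations agree on any fixed bounded interval with probability $1-O(1/\nu)$. It follows that $\Pi(\pp_\nu,v_\nu)\to\Pi$.

Thus Theorem \ref{thm:transfer} applies. Fix an outcome for which its conclusion holds for all $k_0$ at once. For each $\alpha<1/2$, the function $g$ then tends to zero in $C^\alpha$ as $k_0\to\infty$, since it is a Fourier tail of a function with a higher H\"older exponent. By subsection \ref{sub:domains}, for large $k_0$ the domain $\Omega_g$ is embedded and as close to the disk as required. This proves (c) and the last statement of the theorem.\qed

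\begin{proof}[Proof of Corollary \ref{cor:gaps}]
Take the domain given by Theorem \ref{thm:main}, and let $\mu_T$ be its unfolded spectrum shifted by a uniform point of $[0,T]$. Let $\chi\in C_c(\R)$ be non-negative with integral one. The non-negative variables $\int\chi\,\dr\mu_T$ converge in law. By \eqref{eq:weyl}, their means tend to one, which is the mean of the limit. Hence they are uniformly integrable as $T\to\infty$.

For $f\in C_c[0,\infty)$, consider the functional $\mu\mapsto\sum_{y\in\mu}\chi(y)f(y_+-y)$, where $y_+$ is the next point after $y$. It is continuous at configurations without multiple points, and is dominated by a multiple of $\int\chi\,\dr\mu$. Its mean at $\mu_T$ therefore converges to its mean under $\Pi$. The former is $T^{-1}\sum_{x_m\le T}f(x_{m+1}-x_m)+o(1)$, and the latter is the integral of $f$ against the spacing distribution of $\Pi$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:brown}}
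In both parts $J=1$, so $\Pi(\pp,v)$ does not depend on $v$ by Lemma \ref{lem:gauge}. Part (a) is Theorem \ref{thm:transfer} for the constant sequence $\pp_\nu=(1,w,0)$. In this case the coefficients \eqref{eq:ck} do not depend on the choice of $K_\nu$.

For part (b), let $\pp_\nu=(1,w_\nu,0)$. By Theorem \ref{thm:transfer}, we must show that $\Pi(\pp_\nu,0)$ converges to $\mathrm{Sine}_\beta$ rescaled to intensity two. We use the following description of this process, due to Valk\'o and Vir\'ag \cite{VV}. Let $\widetilde Z$ be a complex Brownian motion with standard real and imaginary parts, and let
\begin{equation}\label{eq:sse}
\dr\vartheta_\sigma=\pi\beta\sigma\,\er^{-\beta t/4}\,\dr t+\Re\big((\er^{-\ir\vartheta_\sigma}-1)\,\dr\widetilde Z\big),\qquad \vartheta_\sigma(0)=0.
\end{equation}
Then $\mathcal N(\sigma)=\lim_{t\to\infty}\vartheta_\sigma(t)/2\pi$ exists almost surely and is an integer. It is the counting function of the rescaled process, normalised by $\mathcal N(0)=0$.

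Fix finitely many real values of $\sigma$, including zero. Let $\theta_\sigma$ solve the first equation in \eqref{eq:prufer} with $v=0$ and initial value $\theta$, and put $F_\sigma(\theta)=\theta_\sigma(2\pi)$. On $[0,2\pi-1/\nu]$, the time change
\[
t=4\pi\int_0^sw_\nu^2=\frac4\beta\log\frac{2\pi}{2\pi-s}
\]
turns the equation for $2(\theta_\sigma-\theta_0)$ into \eqref{eq:sse}. The remaining arc changes this difference by $o(1)$ in probability. Thus, for any initial value $\theta$ independent of the noise,
\begin{equation}\label{eq:count}
\pi^{-1}\big(F_\sigma(\theta)-F_0(\theta)\big)\to\mathcal N(\sigma)\quad\text{jointly in law as }\nu\to\infty.
\end{equation}

It remains to pass to the periodic boundary condition. The substitution in the proof of Lemma \ref{lem:gauge}, with $\chi=xs$, shows that $\Pi(\pp_\nu,0)$ is the law of the zero set of
\[
2-\Tr\big(\mathtt B(U)\,\mathtt T_\infty(2\pi,\sigma)\big),
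\]
where $U$ is independent and uniform on $[0,2\pi]$.

By \eqref{eq:growth}, the norm of $\mathtt T_\infty(2\pi,\sigma)$ tends to infinity in probability. So there are random angles $\theta_\sigma^\pm$ such that, modulo $\pi$, the map $F_\sigma$ sends the complement of an $o(1)$-neighbourhood of $\theta^-_\sigma$ into an $o(1)$-neighbourhood of $\theta^+_\sigma$. Applying \eqref{eq:count} with a uniform $\theta$, and using that $\mathcal N$ is integer-valued, we find that $\theta_\sigma^+-\theta_0^+\to0$ modulo $\pi$ in probability.

Put $\theta_*=\theta_0^++U$. Modulo $\pi$, this angle is uniform and independent of the noise, so with high probability it avoids small neighbourhoods of all the $\theta^-_\sigma$. On that event there are integers
\[
n_\sigma=\pi^{-1}\big(F_\sigma(\theta_*)+U-\theta_*\big)+o(1)
\]
such that $F_\sigma+U-\pi n_\sigma$ maps a small closed interval around $\theta_*$ into its interior. The matrix $\mathtt B(U)\mathtt T_\infty(2\pi,\sigma)$ is then hyperbolic, with rotation angle $\pi n_\sigma$.

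By Floquet theory \cite{Wei}, the rotation angle increases by $\pi$ across each spectral band, and each band contributes one periodic eigenvalue, counted with multiplicity. The number of periodic eigenvalues between two hyperbolic points $\sigma<\sigma'$ is therefore $n_{\sigma'}-n_\sigma$. This fact passes from smooth potentials to white noise by \eqref{eq:WZ}, because hyperbolicity is an open condition. By \eqref{eq:count} with $\theta=\theta_*$, these numbers converge jointly in law to $\mathcal N(\sigma')-\mathcal N(\sigma)$. This is the required convergence of point processes.\qed

\end{document}
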